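\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}

\title{Every closed manifold is cobordant to a hyperbolic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{57R75, 57R85, 55N91, 22E40}

\keywords{hyperbolic manifold, cobordism, equivariant Stiefel-Whitney class, real Bott manifold}

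\begin{document}

\begin{abstract}
We prove that every closed smooth manifold of dimension at least two is cobordant to a connected closed hyperbolic manifold. We also prove that an oriented cobordism class of dimension at least two contains such a manifold if and only if its Pontryagin numbers vanish.
\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

Thom \cite{T} classified closed smooth manifolds up to \emph{cobordism}, where two of them are cobordant if their disjoint union bounds a compact manifold. He showed that a cobordism class is determined by its Stiefel-Whitney numbers, and that the cobordism ring is
\begin{equation}\label{Thom}
\N_*=\F_2[y_i\mid i\ge 2,\ i\ne 2^j-1],\qquad \deg y_i=i.
\end{equation}
Representatives of cobordism classes with special geometry have been sought ever since. Davis and Januszkiewicz \cite{DJ}, following Gromov, found an aspherical manifold in every class, and Charney and Davis \cite{CD} made it negatively curved in the polyhedral sense. Later, Ontaneda \cite{O} found in every class a Riemannian manifold with sectional curvature in $[-1-\varepsilon,-1]$, for any given $\varepsilon>0$.

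Constant curvature is a far more rigid condition. For instance, every closed flat manifold of positive dimension bounds \cite{HR}. Consider now \emph{hyperbolic} manifolds, that is, those of constant curvature $-1$. Many closed hyperbolic manifolds with nontrivial characteristic classes are known (see \cite{BRR}), but much less is known about characteristic numbers. The best result we know of is due to Chen \cite{C}, who constructed a nonbounding closed hyperbolic $n$-manifold for every $n\ge 4$ with $n\not\equiv 3\pmod 4$. The remaining dimensions were left open, and we are not aware of an earlier orientable example in any dimension. Both problems are special cases of:

\begin{question}\label{question}
Which cobordism classes contain a closed hyperbolic manifold?
\end{question}

We give a complete answer, in the unoriented and in the oriented case.

\begin{theorem}\label{main}
Every closed smooth manifold of dimension $n\ge 2$ is cobordant to a connected closed hyperbolic manifold.
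\end{theorem}

\begin{theorem}\label{main oriented}
A closed oriented smooth manifold of dimension $n\ge 2$ is oriented cobordant to a connected closed hyperbolic manifold if and only if all of its Pontryagin numbers vanish.
\end{theorem}

The representatives we construct are arithmetic, and in each dimension they all cover one orbifold. By \eqref{Thom} and Wall's computation of the oriented cobordism ring \cite{W}, we get:

\begin{corollary}
There is a nonbounding closed hyperbolic $n$-manifold for every $n\ge 4$, and there is one of odd Euler characteristic for every even $n\ge 2$. An orientable nonbounding one exists if and only if $n=5,9,10,11$ or $n\ge 13$.
\end{corollary}

Our starting point is the method of Hasui, Kishimoto and Kizu \cite{HKK}. The Stiefel-Whitney classes of a $G$-manifold extend over its Borel construction, and they deduced vanishing theorems for moment-angle manifolds and their quotients by restricting the extended classes to a fiber. We use the extended classes to produce characteristic numbers. Instead of restricting them to a fiber, we pull them back to bundles over real Bott manifolds. For smooth actions, these classes and their localization are classical \cite{CF,tD,KS}.

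On the geometric side, the idea of embedding a hyperbolic manifold as a totally geodesic hypersurface and regluing along it by an involution is Chen's \cite{C}, and the embedding comes from Kolpakov, Reid and Slavich \cite{KRS}. Congruence manifolds with commuting reflections were used in \cite{CD}, and free involutions were used to produce geodesic boundaries in \cite{LR}.

In Section \ref{Equivariant}, we show that real Bott manifolds generate the reduced bordism of $B(\Z/2)^k$. In Section \ref{Arithmetic}, we construct hyperbolic manifolds with the equivariant Stiefel-Whitney numbers of $\R P^n$, and we replace bundles over real Bott manifolds by hyperbolic manifolds. Theorem \ref{main} is proved in Section \ref{Proof}, and Theorem \ref{main oriented} in Section \ref{Oriented}.

\section{Equivariant Stiefel-Whitney number}\label{Equivariant}

This section collects the equivariant Stiefel-Whitney numbers into a power series, and studies its coefficients. From now on, manifolds and actions are smooth, manifolds may be disconnected, and actions need not be effective. Cohomology has coefficients in $\F_2$, and $P(\xi)$ denotes the projective bundle of a real vector bundle $\xi$. Let $G_k=(\Z/2)^k$, so that $H^*(BG_k)=\F_2[t_1,\ldots,t_k]$.

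Let $R=\F_2[b_1,b_2,\ldots]$ with $\deg b_i=i$, and put
\[
b(t)=1+b_1t+b_2t^2+\cdots,\qquad e(t)=t/b(t).
\]
Let $b(\xi)$ be the multiplicative characteristic class whose value on a line bundle $\ell$ is $b(w_1(\ell))$. Its coefficients with respect to the $b_i$ span the polynomials in the Stiefel-Whitney classes. Hence $[Y]\mapsto\int_Yb(TY)$ embeds $\N_*$ in $R$ as a graded ring, and we regard it as an inclusion.

For a closed $G_k$-manifold $X$, we define
\[
\Phi_X=\int_Xb(TX\times_{G_k}EG_k)\in R[[t_1,\ldots,t_k]]
\]
by integration along the fiber of $X\times_{G_k}EG_k\to BG_k$. Its constant term is $[X]$. More generally, let $Y$ be a closed manifold and $\lambda\in H^1(Y)^k$. We regard $\lambda$ as a map $Y\to BG_k$, and write $Y\times_\lambda X$ for the pullback of the Borel construction. Its tangent bundle is the sum of the pullbacks of $TY$ and $TX\times_{G_k}EG_k$, so
\begin{equation}\label{bundle}
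[Y\times_\lambda X]=\int_Yb(TY)\Phi_X(\lambda).
\end{equation}
The localization formula \cite{tD,KS} states that, after inverting the nonzero linear forms in the $t_i$,
\begin{equation}\label{localization}
\Phi_X=\sum_F\int_F\frac{b(TX\times_{G_k}EG_k)|_F}{\mathrm{eu}(\nu_F)}.
\end{equation}
Here $F$ ranges over the components of $X^{G_k}$, and $\mathrm{eu}(\nu_F)$ is the top equivariant Stiefel-Whitney class of the normal bundle. For example, let $G_n$ act on $\R P^n$ by changing the signs of the last $n$ coordinates. Setting $t_0=0$, we have
\begin{equation}\label{RP}
\Phi_{\R P^n}=\sum_{i=0}^n\prod_{j\ne i}\frac{1}{e(t_i+t_j)}.
\end{equation}

A class $[Y,\lambda]\in\N_*(BG_k)$ is determined by its Stiefel-Whitney numbers \cite[\S 17]{CF}. So we identify it with the $R$-linear map
\[
R[[t_1,\ldots,t_k]]\to R,\qquad\psi\mapsto\int_Yb(TY)\psi(\lambda).
\]
Put $x_i=e(t_i)$. Then $R[[t_1,\ldots,t_k]]=R[[x_1,\ldots,x_k]]$, and for a multi-index $\alpha$, we let $\partial_\alpha(\psi)$ be the coefficient of $x^\alpha$ in $\psi$. Let $\ell_i$ be the line bundle with $w_1(\ell_i)=\lambda_i$, and let $Y_\alpha$ be the zero set of a generic section of $\bigoplus_i\ell_i^{\oplus\alpha_i}$. Then $\int_Yb(TY)\prod_ie(\lambda_i)^{\alpha_i}=[Y_\alpha]$, and so
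\begin{equation}\label{expansion}
[Y,\lambda]=\sum_\alpha[Y_\alpha]\partial_\alpha,\qquad Y_0=Y.
\end{equation}

A \emph{real Bott manifold} is a point, or a manifold $Y'=P(\ell\oplus\R)$ for a line bundle $\ell$ over a real Bott manifold $Y$. Let $\mu=w_1(\ell)$, and let $u\in H^1(Y')$ be the class of the tautological bundle. Then $H^*(Y')=H^*(Y)[u]/(u^2+\mu u)$, and the tangent bundle along the fibers is the pullback of $\ell$. Every element of $H^1(Y')^k$ has the form $\lambda+\tau u$ with $\lambda\in H^1(Y)^k$ and $\tau\in G_k$. For $\psi\in R[[t_1,\ldots,t_k]]$, we define a power series in one more variable by
\[
(D_\tau\psi)(t,s)=\frac{\psi(t+\tau s)+\psi(t)}{e(s)}.
\]
Integration along the fiber sends $1$ to $0$, and $u^j$ to $\mu^{j-1}$ for $j\ge1$. Thus
\begin{equation}\label{Bott step}
\int_{Y'}b(TY')\psi(\lambda+\tau u)=\int_Yb(TY)(D_\tau\psi)(\lambda,\mu).
\end{equation}

Let $\BB_k\subset\N_*(BG_k)$ be the additive subgroup generated by the classes $[Y,\lambda]$ with $Y$ a real Bott manifold. Given such a pair, take $\ell=\ell_i$ and replace the entry $\lambda_i$ by $u$. By \eqref{Bott step}, this turns $z=[Y,\lambda]$ into the map $\psi\mapsto z((\psi+\psi|_{x_i=0})/x_i)$. Therefore
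\begin{equation}\label{shift}
a\partial_\alpha\in\BB_k\quad\text{implies}\quad a\partial_{\alpha+\beta}\in\BB_k\quad\text{for every multi-index }\beta.
\end{equation}
In particular, every $\partial_\alpha$ belongs to $\BB_k$, since $\partial_0$ is the class of a point.

We will use the formal group law
\[
f(x,y)=e(e^{-1}(x)+e^{-1}(y))=x+y+\sum_{j,l\ge1}a_{jl}x^jy^l,
\]
where $e^{-1}$ is the compositional inverse and $\deg a_{jl}=j+l-1$. The next fact is due to Quillen \cite{Q}, and we include a short proof.

\begin{lemma}\label{generators}
The elements $a_{jl}$ belong to $\N_*$ and generate it as a ring.
\end{lemma}

\begin{proof}
The operation $[Y,(\lambda_1,\lambda_2)]\mapsto[Y,\lambda_1+\lambda_2]$ sends $a\partial_{(j,l)}$, for $a\in\N_*$ and $j,l\ge1$, to
\begin{equation}\label{sum}
aa_{jl}\partial_1+\sum_{i=2}^{j+l}a\,\partial_{(j,l)}(f^i)\,\partial_i.
\end{equation}
Taking $a=1$, we get $a_{jl}\in\N_*$ from \eqref{expansion}. Modulo decomposable elements of $R$, we have $a_{jl}\equiv\binom{j+l}{j}b_{j+l-1}$. So if $d+1$ is not a power of $2$, some $a_{jl}$ of degree $d$ is indecomposable in $R$, hence in $\N_*$. The lemma now follows from \eqref{Thom}.
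\end{proof}

Let $\widetilde\N_*(BG_k)$ be the kernel of $\N_*(BG_k)\to\N_*$. By the above, it is the free $\N_*$-module on the $\partial_\alpha$ with $\alpha\ne0$. The point of the following proposition is that real Bott manifolds generate it as a group, and not merely as a module.

\begin{proposition}\label{Bott}
$\widetilde\N_*(BG_k)\subset\BB_k$.
\end{proposition}

\begin{proof}
Let $A=\{a\in\N_*\mid a\partial_1\in\BB_1\}$, which is a subgroup containing $1$. If $a\in A$, then $a\partial_\alpha\in\BB_k$ for all $k$ and $\alpha\ne0$, as we see by including $G_1$ as a factor of $G_k$ and applying \eqref{shift}. So it suffices to prove that $\N_dA\subset A$ for all $d$.

We induct on $d$, the case $d=0$ being trivial. By the induction hypothesis, multiplication by a decomposable element of degree $d$ preserves $A$. By Lemma \ref{generators}, it remains to show that $aa_{jl}\in A$ for $a\in A$ and $j+l-1=d$. Since $a\partial_{(j,l)}\in\BB_2$, the element \eqref{sum} belongs to $\BB_1$. For $i\ge2$, the coefficient $\partial_{(j,l)}(f^i)\in\N_*$ has degree $j+l-i<d$, so $a\,\partial_{(j,l)}(f^i)\in A$. Thus every term of \eqref{sum} with $i\ge2$ belongs to $\BB_1$, and hence so does $aa_{jl}\partial_1$.
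\end{proof}

We close this section with a fact on $\R P^2$-bundles, in the spirit of Stong \cite{S}.

\begin{lemma}\label{even Euler}
The set $I=\{z(\Phi_{\R P^2})\mid z\in\widetilde\N_*(BG_2)\}$ consists, in each degree, of exactly the classes with even Euler characteristic. In particular, each such class has the form $[P(\xi)]+[Y\times\R P^2]$ for a vector bundle $\xi\to Y$ of rank $3$.
\end{lemma}

\begin{proof}
By \eqref{bundle}, a homogeneous element of $I$ is the class of some $P(\xi)$ over a manifold $Y$ with $[Y]=0$, so it has even Euler characteristic. Also by \eqref{bundle}, all $\partial_\alpha(\Phi_{\R P^2})$ lie in $\N_*$, and $I$ is the ideal generated by those with $\alpha\ne0$. Writing $x=x_1$, $y=x_2$ and $f=f(x,y)$, we get from \eqref{RP} that
\[
\Phi_{\R P^2}=\frac1{xy}+\frac1{xf}+\frac1{yf},\qquad\text{that is,}\qquad f=\frac{x+y}{1+xy\Phi_{\R P^2}}.
\]
Modulo $I$, the series $\Phi_{\R P^2}$ is the constant $[\R P^2]$, so every $a_{jl}$ is a polynomial in $[\R P^2]$. By Lemma \ref{generators}, $\N_*/I$ is spanned by the powers of $[\R P^2]$. These have odd Euler characteristic, which proves the lemma.
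\end{proof}

\section{Arithmetic manifold}\label{Arithmetic}

This section realizes the operator $D_\tau$ and the series $\Phi_{\R P^n}$ by hyperbolic manifolds. Let $n\ge2$, $\varphi=(1+\sqrt5)/2$ and $\OO=\Z[\varphi]$. Let $L_n$ be the free $\OO$-module with basis $\epsilon_0,\ldots,\epsilon_n$, equipped with the unimodular form
\[
\langle v,w\rangle=-\varphi v_0w_0+v_1w_1+\cdots+v_nw_n.
\]
We regard $\Hy^n\subset\R P^n$ as the set of negative lines. The Galois conjugate form is positive definite, so $\Gamma_n=O(L_n)/\{\pm1\}$ is a cocompact arithmetic lattice of simplest type. We identify $\Gamma_n$ with the subgroup of $O(L_n)$ preserving each half of the negative cone. Then $\Gamma_n$ is the subgroup of $\Gamma_{n+1}$ fixing $\epsilon_{n+1}$, and it preserves the hyperplane $\Hy^n\subset\Hy^{n+1}$ and each of its sides. The reflection in this hyperplane also belongs to $\Gamma_{n+1}$.

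\begin{definition}
A \emph{$\Gamma$-manifold} of dimension $n$ is a closed manifold with an atlas of charts into $\Hy^n$ whose transition maps are locally given by elements of $\Gamma_n$. A \emph{mirror} in it is a closed connected embedded hypersurface which is given in charts by fixed hyperplanes of reflections in $\Gamma_n$.
\end{definition}

Each component of a $\Gamma$-manifold is $H\backslash\Hy^n$ for a torsion-free subgroup $H\subset\Gamma_n$ of finite index. Actions on $\Gamma$-manifolds are always assumed to be locally given by elements of $\Gamma_n$. We say that an oriented $G_k$-manifold has \emph{character} $\omega\colon G_k\to\Z/2$ if each $g$ multiplies the orientation by $(-1)^{\omega(g)}$.

We will often cut $\Gamma$-manifolds along disjoint mirrors, and glue copies of the pieces by a free involution of their total boundary which is locally given by elements of $\Gamma_n$. The result is a $\Gamma$-manifold in which the seams are mirrors. Indeed, after composing with a reflection if necessary, such an element puts the two collars on opposite sides of the hyperplane.

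\begin{definition}
Let $\HH_n\subset\N_n$ be the subgroup of classes of $\Gamma$-manifolds having a mirror in every component. Let $\HH_n^+\subset\HH_n$ be the subgroup of classes of orientable such manifolds.
\end{definition}

We need two known properties of $\Gamma_n$. Recall that a group $H$ is \emph{good} if it has the same cohomology as its profinite completion $\widehat H$ with all finite coefficient modules.

\begin{theorem}\label{special}
Every convex cocompact subgroup of $\Gamma_n$ is closed in the profinite topology of $\Gamma_n$, and is good.
\end{theorem}

Indeed, $\Gamma_n$ is a virtually compact special hyperbolic group \cite{BHW,HW2}. Quasiconvex subgroups of such groups are separable and virtually compact special \cite{HW1}, and virtually compact special groups are good \cite{MZ}. The next two lemmas adapt the argument of \cite{KRS} to group actions.

\begin{lemma}\label{cover}
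Let $H\subset\Gamma_n$ be torsion-free and convex cocompact, and let $K\subset H\backslash\Hy^n$ be compact. There is an orientation-preserving normal subgroup $\Lambda\subset\Gamma_n$ of finite index such that $H\Lambda$ is torsion-free and $K$ injects into $H\Lambda\backslash\Hy^n$.
\end{lemma}

\begin{proof}
The required properties are preserved by shrinking $\Lambda$, so we may arrange them separately. Choose a compact set $\widetilde K\subset\Hy^n$ mapping onto $K$. Only finitely many $\gamma\in\Gamma_n-H$ satisfy $\gamma\widetilde K\cap\widetilde K\ne\emptyset$, and by Theorem \ref{special}, some $H\Lambda$ contains none of them. Then $K$ injects.

By Theorem \ref{special} applied to the finite index subgroups of $H$, the closure of $H$ in $\widehat\Gamma_n$ is $\widehat H$. Since $H$ is good and has finite cohomological dimension, $\widehat H$ has finite cohomological dimension, so it is torsion-free. Let $\gamma\in\Gamma_n$ be a nontrivial element of finite order. As $\Gamma_n$ is residually finite, the conjugacy class of $\gamma$ in $\widehat\Gamma_n$ is a compact set disjoint from $\widehat H$. The two sets remain disjoint in some finite quotient $\Gamma_n/\Lambda$. Since $\Gamma_n$ has finitely many conjugacy classes of elements of finite order, we can make $H\Lambda$ torsion-free.
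\end{proof}

\begin{lemma}\label{embedding}
Let $X$ be an $n$-dimensional $\Gamma$-manifold with a $G_k$-action. There is a compact $G_k$-manifold $W$, obtained by cutting an $(n+1)$-dimensional $\Gamma$-manifold with a $G_k$-action along mirrors, such that:
\begin{enumerate}
\item $\partial W=X_+\sqcup X_-$ consists of two equivariant copies of $X$, and meets every component of $W$;
\item if $X$ is oriented with character $\omega$, then so is $W$, and $X_\pm$ has the orientation of $\pm X$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $X=G_k\times_GX_0$, where $G$ is the stabilizer of a component $X_0=H\backslash\Hy^n$. Then $G$ acts through $N_{\Gamma_n}(H)/H$. The group $H$ is convex cocompact in $\Gamma_{n+1}$, and $H\backslash\Hy^{n+1}\cong X_0\times\R$. Apply Lemma \ref{cover} to $K=X_0\times[-1,1]$. Then $X_0$ is a two-sided mirror in $H\Lambda\backslash\Hy^{n+1}$. Since $N_{\Gamma_n}(H)$ normalizes $H\Lambda$, the action of $G$ extends to this manifold, preserving the sides of $X_0$. Cut along $X_0$ to get $W_0$, and put $W=G_k\times_GW_0$.

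In case (2), $H\Lambda$ preserves orientation, so the product orientation near $X_0$ extends to $W_0$, with character $\omega|_G$. We extend it to $W$ by means of $\omega$.
\end{proof}

The following construction is a hyperbolic counterpart of the mapping torus operation of Conner and Floyd \cite{CF}, and an equivariant form of Chen's regluing \cite{C}.

\begin{lemma}\label{double}
Let $X$ be as in Lemma \ref{embedding}, and let $\tau\in G_k$. There is an $(n+1)$-dimensional $\Gamma$-manifold $X'$ with a $G_{k+1}$-action and a mirror in every component such that $\Phi_{X'}=D_\tau\Phi_X$. If $X$ is oriented with character $\omega$ and $\omega(\tau)=0$, then $X'$ is oriented with character $\omega+s$, where $s$ is the last coordinate of $G_{k+1}$.
\end{lemma}

\begin{proof}
Let $X'$ be the quotient of $W\times\{0,1\}$ by
\[
(p,0)\sim(\tau p,1)\quad(p\in X_+),\qquad(p,0)\sim(p,1)\quad(p\in X_-).
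\]
The group $G_k$ acts on both copies of $W$, and the last generator $\sigma$ of $G_{k+1}$ exchanges them. Then all fixed points of $G_{k+1}$ lie on the seams $X_\pm$. The element $\sigma$ acts as $\tau$ on $X_+$ and trivially on $X_-$, so the series of the seams are $\Phi_X(t+\tau s)$ and $\Phi_X(t)$. The normal bundle of each seam is the trivial line bundle with weight $s$. Comparing \eqref{localization} for $X'$ and for the seams, we get
\[
\Phi_{X'}=\frac{b(s)}{s}\bigl(\Phi_X(t+\tau s)+\Phi_X(t)\bigr)=D_\tau\Phi_X.
\]
If $\omega(\tau)=0$, opposite orientations on the two copies of $W$ fit together, and $\sigma$ reverses the resulting orientation.
\end{proof}

\begin{proposition}\label{Bott bundle}
Let $X$ be a $\Gamma$-manifold with a $G_k$-action and a mirror in every component. Let $Y$ be a real Bott manifold and $\lambda\in H^1(Y)^k$. Then $[Y\times_\lambda X]\in\HH_*$. If $X$ is oriented with character $\omega$ and $\omega(\lambda)=w_1(Y)$, then $[Y\times_\lambda X]\in\HH_*^+$.
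\end{proposition}

\begin{proof}
We induct on the dimension of the base, for all $X$ and $k$ at once. The case of a point is trivial. For $Y'=P(\ell\oplus\R)\to Y$, it follows from \eqref{bundle}, \eqref{Bott step} and Lemma \ref{double} that
\[
[Y'\times_{\lambda+\tau u}X]=[Y\times_{(\lambda,\mu)}X'].
\]
This proves the first statement. In the oriented case, the hypothesis for $Y'$ reads
\[
\omega(\lambda)+\omega(\tau)u=w_1(Y')=w_1(Y)+\mu.
\]
Hence $\omega(\tau)=0$ and $(\omega+s)(\lambda,\mu)=w_1(Y)$, so the induction hypothesis applies to $X'$ and $Y$.
\end{proof}

Next we construct the fibers to which Proposition \ref{Bott bundle} will be applied. Consider the homomorphism $\OO\to\F_{11}$ sending $\varphi$ to $8$. It is chosen so that $-\varphi$ maps to the square $3=5^2$, whereas $2$ is not a square. Let $\Delta$ be the kernel of $O(L_n)\to O(L_n\otimes\F_{11})$, and let $Q$ be the image. By Minkowski's lemma, $\Delta$ is torsion-free. So
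\[
M_n=\Delta\backslash\Hy^n
\]
is a connected $\Gamma$-manifold on which $Q$ acts, with $-1$ acting trivially. Let $r_i\in Q$ change the sign of the $i$-th coordinate, for $0\le i\le n$. We let $G_n$ act on $M_n$ through $r_1,\ldots,r_n$. Note that $r_0$ acts as $r_1\cdots r_n$.

\begin{proposition}\label{model}
The manifold $M_n$ contains a mirror and satisfies $\Phi_{M_n}=\Phi_{\R P^n}$. If $n$ is odd, then moreover:
\begin{enumerate}
\item $M_n$ is orientable, with character $t_1+\cdots+t_n$;
\item the fixed set of $r_0$ consists of finitely many points and a hypersurface of odd Euler characteristic;
\item some element $J\in Q$ acts on $M_n$ as a free involution.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $p\in M_n$, and let $\tilde p\in\Hy^n$ be a lift. The stabilizer of $\tilde p$ in $O(L_n)$ maps isomorphically onto the stabilizer of $p$ in $Q$. We denote the inverse isomorphism by $g\mapsto\tilde g$.

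Suppose that $r_i$ fixes $p$. Since $11$ is odd, the involutions $\tilde r_i$ and $r_i$ have eigenspaces of the same dimensions. As $\OO$ is a principal ideal domain, $\tilde r_i$ is the reflection in a primitive vector $v_i\in L_n$, which reduces to a nonzero multiple of $\epsilon_i$. The invariant line $\tilde p$ is either $\R v_i$ or orthogonal to $v_i$. Accordingly, the fixed set of $r_i$ near $p$ is an isolated point or a mirror. The latter occurs for $r_n$ at the image $o$ of $\R\epsilon_0$.

Now suppose that $p$ is fixed by $G_n$. Since the reflections $\tilde r_0,\ldots,\tilde r_n$ are distinct and commute, $v_0,\ldots,v_n$ form an orthogonal basis of $\R^{n+1}$. So $\tilde p=\R v_i$ for exactly one $i$, and we say that $p$ has \emph{type} $i$. The weights of $G_n$ at $p$ are then $t_i+t_j$ for $j\ne i$.

Let $j\ne i$. Then $\langle v_j,v_j\rangle$ is totally positive. By unimodularity, there is $w\in L_n$ with $\langle w,v_j\rangle=1$, and $\tilde r_jw\in L_n$ shows that $\langle v_j,v_j\rangle$ divides $2$. In $\OO$, the element $2$ is prime and totally positive units are squares. So after multiplying $v_j$ by a unit, $\langle v_j,v_j\rangle$ is $1$ or $2$. Its image in $\F_{11}$ is a square, hence it is $1$. It follows that $v_0,\ldots,v_n$ form a basis of $L_n$. Comparing determinants, we may rescale $v_i$ by a unit so that $\langle v_i,v_i\rangle=-\varphi$.

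Let $\pi$ be the transposition $(0\ i)$, understood as the identity if $i=0$. We have shown that $\epsilon_j\mapsto v_{\pi(j)}$ defines an element of $O(L_n)$. Its image $\gamma\in Q$ satisfies $\gamma o=p$. In the orthonormal basis $\epsilon_0/5,\epsilon_1,\ldots,\epsilon_n$ of $L_n\otimes\F_{11}$, it is a signed permutation matrix with underlying permutation $\pi$.

Let $m_i$ be the number of fixed points of type $i$. If $i=0$, then $\gamma$ is a product of some $r_j$, so $p=o$. Thus $m_0=1$. Setting all $b_j=0$ in \eqref{localization} gives
\[
\sum_{i=0}^n\frac{m_i}{\prod_{j\ne i}(t_i+t_j)}=0.
\]
Multiplying by $t_i$ and setting $t_i=0$, we get $m_i\equiv m_0\pmod2$. Hence $\Phi_{M_n}=\Phi_{\R P^n}$ by \eqref{localization} and \eqref{RP}.

Let $n$ be odd. A matrix preserves the orientation of $\R P^n$ exactly when its determinant is positive, and the elements of $\Delta$ have determinant $1$. This gives (1). The hypersurface fixed by $r_0$ is $G_n$-invariant and contains exactly $m_1+\cdots+m_n$ fixed points of $G_n$. This number is odd, which gives (2). Finally, every type occurs, so $Q$ contains all signed permutation matrices. One of them, say $J$, satisfies $J^2=-1$. If $J$ fixed a point $p$, then $\tilde J$ would satisfy $\tilde J^2=-1$ and preserve the real line $\tilde p$, which is impossible. This gives (3).
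\end{proof}

\section{Proof of Theorem \ref{main}}\label{Proof}

The manifolds obtained so far may be disconnected. This section joins their components, and then deduces Theorem \ref{main}.

\begin{proposition}\label{connected}
Every class in $\HH_n$ is represented by a connected $\Gamma$-manifold, and every class in $\HH_n^+$ by a connected orientable one.
\end{proposition}

\begin{proof}
Let $X_1,\ldots,X_m$ be the components of a representative. Adding two copies of the orientation cover of $M_n$, we may assume $m\ge1$. Cut $X_i$ along a mirror, and let $U_i$ be a boundary component of the result. Then $U_i=H_i\backslash\Pi_i$, where $\Pi_i$ is the hyperplane of a reflection in $\Gamma_n$, and $H_i\subset\Gamma_n$ is a torsion-free subgroup preserving each side of $\Pi_i$. Let $(U_0,H_0,\Pi_0)$ be an extra copy of $(U_1,H_1,\Pi_1)$.

First, we place all $U_i$ in one manifold by Klein combination. The group $H_i$ acts freely, properly discontinuously and cocompactly on $\overline{\Hy}{}^n-\partial_\infty\Pi_i$. So there is a half-space whose closure $E_i\subset\overline{\Hy}{}^n$ is disjoint from $\overline\Pi_i$ and from its own nontrivial $H_i$-translates. Let $E_i^*$ be the closure of the complement of $E_i$. The pairs of fixed points of loxodromic elements of $\Gamma_n$ are dense in $\partial\Hy^n\times\partial\Hy^n$. Hence, after conjugating each $H_i$ by a high power of such an element, we may assume that $E_0^*,\ldots,E_m^*$ are disjoint.

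Remove the interior of $E_i$ from $H_i\backslash\Hy^n$, and attach what remains to $\Hy^n-\bigcup_j\operatorname{Int}E_j^*$ along the hyperplane bounding $E_i$. Doing so for all $i$ gives the manifold $H\backslash\Hy^n$, where $H=H_0*\cdots*H_m\subset\Gamma_n$. It becomes compact when its boundary at infinity is added, so $H$ is convex cocompact. It contains the $U_i$ as disjoint two-sided hypersurfaces, and a base point in the central piece can be joined to each $U_i$ by a path whose interior meets none of them.

Apply Lemma \ref{cover} to a compact neighborhood of these hypersurfaces and paths. Cut $H\Lambda\backslash\Hy^n$ along all $U_i$, and let $C$ be the component containing the base point. The paths single out a copy of each of $U_0,\ldots,U_m$ in $\partial C$. Let $C'$ be the double of $C$ along all boundary components other than these copies of $U_1,\ldots,U_m$. It is connected because we have doubled along $U_0$, and its boundary consists of two copies of each of $U_1,\ldots,U_m$.

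For $1\le i\le m$, glue the first copy of $U_i$ in $\partial C'$ to the cut manifold $X_i$. Then close the cut as before, with the second copy in place of $U_i$. This yields a connected $\Gamma$-manifold $X$. As a smooth manifold, $X$ is obtained from $X_1\sqcup\cdots\sqcup X_m\sqcup DC$, where $DC$ is the full double, by cutting along bicollared copies of $U_i$ in $X_i$ and in $DC$ and regluing crosswise. This operation is realized by the cobordism which attaches $U_i\times[-1,1]\times[0,1]$ along the two bicollars. Since $DC$ bounds, $[X]=\sum_i[X_i]$.

If all $X_i$ are orientable, then $H\Lambda$ preserves orientation. So $C'$ is orientable, and the two copies of $U_i$ get opposite orientations. Orienting each $X_i$ to match the first copy, we obtain an orientation of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $a\in\N_n$ have even Euler characteristic. By Lemma \ref{even Euler} and Proposition \ref{model}, $a=z(\Phi_{M_2})$ for some $z\in\widetilde\N_{n-2}(BG_2)$. By Proposition \ref{Bott} and \eqref{bundle}, $a$ is a sum of classes $[Y\times_\lambda M_2]$ with $Y$ a real Bott manifold. Hence $a\in\HH_n$ by Proposition \ref{Bott bundle}. Odd Euler characteristic occurs only for even $n$, and in that case $[M_n]=[\R P^n]\in\HH_n$ has odd Euler characteristic. Thus $\HH_n=\N_n$, and Proposition \ref{connected} finishes the proof.
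\end{proof}

\section{Oriented manifold}\label{Oriented}

This section proves Theorem \ref{main oriented}. The Pontryagin forms of a metric of constant curvature vanish, so the condition in the theorem is necessary. By Wall \cite{W}, an oriented cobordism class is determined by its Pontryagin and Stiefel-Whitney numbers, and the classes with vanishing Pontryagin numbers are the torsion classes. Let $T_n\subset\N_n$ be the image of the torsion subgroup of $\Omega_n^{SO}$. By Proposition \ref{connected}, it remains to prove that
\[
T_n\subset\HH_n^+.
\]

The argument has three steps. First, we represent each class in $T_n$ by a manifold with an involution. The following lemma is known (cf.\ \cite{R}), and we recall how it follows from \cite{W}.

\begin{lemma}\label{involution}
Every class in $T_n$ is represented by a closed oriented manifold with an orientation-reversing involution.
\end{lemma}

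\begin{proof}
Let $\mathfrak W_*\subset\N_*$ be the subring of classes of manifolds whose $w_1$ is pulled back from a circle. Wall proved that $T_n=\partial\mathfrak W_{n+1}$, where the additive map $\partial$ takes a regular fiber of the map to the circle. He also proved that $\mathfrak W_*$ is generated by classes of orientable manifolds and of mapping tori of orientation-reversing involutions on orientable Dold manifolds.

Consider a product of these generators containing $r$ mapping tori. If $r=0$, then $\partial$ vanishes on it. If $r\ge1$, it is a bundle over $(S^1)^r$, and $\partial$ restricts this bundle to the kernel of the multiplication $(S^1)^r\to S^1$. The involution of the first Dold manifold commutes with the monodromy. So it acts fiberwise on the restricted bundle, reversing orientation.
\end{proof}

Second, we compute such a class modulo $\HH_n^+$ from the fixed set. For $i\ge0$ and a closed manifold $Y$ of dimension $n-2i-1$, put
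\[
\pi_i(Y)=[P(\det TY\oplus\R^{2i+1})]\in\N_n/\HH_n^+.
\]
This depends only on $[Y]$, and is additive. Moreover $\pi_0=0$, because the projective bundle of a plane bundle bounds a disk bundle.

\begin{lemma}\label{projective}
If $\nu\to Y$ is an orientable vector bundle of rank $2i+1$, then $[P(\det TY\oplus\nu)]=\pi_i(Y)$ in $\N_n/\HH_n^+$.
\end{lemma}

\begin{proof}
The case $i=0$ is trivial, so let $i\ge1$. The assignment $(Y,\nu)\mapsto[P(\det TY\oplus\nu)]$ defines a homomorphism on $\N_*(BSO(2i+1))$. The inclusion of the diagonal subgroup $G_{2i}\subset SO(2i+1)$ induces a surjection in the mod 2 homology of classifying spaces, hence in unoriented bordism. So $[Y,\nu]+[Y,\R^{2i+1}]$ comes from $\widetilde\N_*(BG_{2i})$.

By Proposition \ref{Bott}, it suffices to show that $[P(\det TY\oplus\nu)]\in\HH_n^+$ when $Y$ is a real Bott manifold and $\nu=\ell_1\oplus\cdots\oplus\ell_{2i+1}$ is an orientable sum of line bundles. Put $\lambda_j=w_1(\ell_j)+w_1(Y)$. By \eqref{bundle} and Proposition \ref{model},
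\[
[P(\det TY\oplus\nu)]=[Y\times_\lambda\R P^{2i+1}]=[Y\times_\lambda M_{2i+1}].
\]
Since $\sum_j\lambda_j=w_1(Y)$, this class lies in $\HH_n^+$ by Proposition \ref{Bott bundle}.
\end{proof}

Let $X$ be a closed oriented $n$-manifold with an orientation-reversing involution. All of its fixed components have odd codimension. Let $F_i$ be the union of those of codimension $2i+1$, and put
\[
\delta(X)=\sum_ii\,\chi(F_i)\in\Z/2.
\]

\begin{proposition}\label{delta}
If $n\not\equiv1\pmod4$, then $[X]\in\HH_n^+$. If $n\equiv1\pmod4$, there is an element $q\in\N_n/\HH_n^+$, independent of $X$, such that $[X]=\delta(X)q$ in $\N_n/\HH_n^+$.
\end{proposition}

\begin{proof}
Let $\nu_i$ be the normal bundle of $F_i$. By Conner and Floyd \cite[\S 24]{CF}, $[X]=\sum_i[P(\nu_i\oplus\R)]$ in $\N_n$. Since $\nu_i$ has odd rank and $w_1(\nu_i)=w_1(F_i)$, the bundle $\nu_i\otimes\det TF_i$ is orientable. So Lemma \ref{projective} gives
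\begin{equation}\label{fixed}
[X]=\sum_i\pi_i(F_i)\quad\text{in }\N_n/\HH_n^+.
\end{equation}

Let $Y$ be a closed manifold of dimension $n-2i-2j-1$, let $\xi\to Y$ be an orientable bundle of rank $2i+1$, and let $\eta=(\det TY)^{\oplus(2j+1)}$. Then $P(\xi\oplus\eta)$ is orientable, and we consider two orientation-reversing involutions on it. The first negates one summand of $\eta$, and fixes a copy of $Y$ and a hypersurface. The second negates all of $\eta$, and fixes $P(\xi)$ and $P(\eta)=Y\times\R P^{2j}$. Applying \eqref{fixed} to both, we obtain
\begin{equation}\label{relation}
\pi_{i+j}(Y)=\pi_j(P(\xi))+\pi_i(Y\times\R P^{2j}).
\end{equation}
In particular, $\pi_j(P(\xi))=\pi_j(Y\times\R P^2)$ for every orientable $\xi$ of rank $3$. The same holds for every $\xi$ of rank $3$, since we may tensor $\xi$ with $\det\xi$. By Lemma \ref{even Euler}, $\pi_j$ vanishes on all classes of even Euler characteristic.

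If $n$ is even, all $F_i$ have odd dimension, so $[X]\in\HH_n^+$ by \eqref{fixed}. Let $n=2m+1$, and put $q_i=\pi_i(\R P^{2m-2i})$ for $0\le i\le m$. Then $\pi_i(Y)=\chi(Y)q_i$. Taking $Y$ of odd Euler characteristic in \eqref{relation}, we get $q_{i+j}=q_i+q_j$. Hence $q_i=iq_1$, and \eqref{fixed} becomes $[X]=\delta(X)q_1$. Finally, $mq_1=q_m=[\R P^n]=0$, so $q_1=0$ if $m$ is odd.
\end{proof}

Third, we show that $q$ vanishes, by using the free involution in Proposition \ref{model}.

\begin{lemma}\label{odd delta}
If $n\equiv1\pmod4$ and $n\ge5$, there is an oriented $n$-dimensional $\Gamma$-manifold $X$, with a mirror in every component and an orientation-reversing involution, such that $\delta(X)=1$.
\end{lemma}

\begin{proof}
Let $V=M_{n-2}$. By Proposition \ref{model}, $V$ has a free involution $J$, and the fixed set of $r_0$ is $Z\sqcup F$, where $Z$ is finite, $\dim F=n-3$ and $\chi(F)$ is odd. Apply Lemma \ref{embedding} to $V$ with the trivial group, to get $W$ with $\partial W=V_+\sqcup V_-$. Let $N$ be the $\Gamma$-manifold obtained from $W\times\{0,1\}$ by the identifications
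\[
(p,0)\sim(r_0p,1)\quad(p\in V_+),\qquad(p,j)\sim(Jp,j)\quad(p\in V_-,\ j=0,1).
\]
Exchanging the two copies of $W$ defines an involution $\tau$ of $N$, whose fixed set is $Z\sqcup F\subset V_+$. Since $\dim N=n-1$, all of its fixed components have even codimension.

Let $\widetilde N$ be the orientation cover of $N$ with its canonical orientation. Let $\iota_0$ be the covering involution, and let $\tilde\tau$ be the orientation-preserving lift of $\tau$. As the codimensions are even, $\tilde\tau$ fixes both points over each fixed point of $\tau$. Hence $\iota_0$ and $\iota_1=\iota_0\tilde\tau$ are commuting free involutions, and both reverse orientation.

Apply Lemma \ref{embedding} to $\widetilde N$ with the action of $\langle\iota_0,\iota_1\rangle$, to get an oriented $W'$ with $\partial W'=\widetilde N_+\sqcup\widetilde N_-$. For $j=0,1$, let $X_j$ be obtained from $W'$ by gluing $\widetilde N_-$ to itself by $\iota_0$, and $\widetilde N_+$ to itself by $\iota_j$. The gluing maps reverse orientation, so $X_j$ is an oriented $\Gamma$-manifold with a mirror in every component. The action of $\iota_0$ on $W'$ descends to an orientation-reversing involution of $X_j$.

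We compare the two fixed sets. Since $\iota_0$ acts freely on $\partial W'$, its fixed set in $W'$ is a closed submanifold of the interior, and contributes equally to $\delta(X_0)$ and $\delta(X_1)$. Each seam made with $\iota_0$ is a fixed hypersurface, and contributes nothing. In the seam $\widetilde N_+/\iota_1$ of $X_1$, the fixed points are the images of the points $p$ with $\iota_0p=\iota_1p$, that is, $\tilde\tau p=p$. They form a copy of $Z\sqcup F$, of codimensions $n$ and $3$ in $X_1$. Therefore
\[
\delta(X_0)+\delta(X_1)=\frac{n-1}{2}|Z|+\chi(F)=1,
\]
and one of $X_0$ and $X_1$ is the required manifold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main oriented}]
Suppose that $n\equiv1\pmod4$. The manifold in Lemma \ref{odd delta} has its class in $\HH_n^+$, so the element $q$ in Proposition \ref{delta} is zero. Thus, for every $n\ge2$, each closed oriented $n$-manifold with an orientation-reversing involution has its class in $\HH_n^+$. By Lemma \ref{involution}, $T_n\subset\HH_n^+$, as required.
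\end{proof}

\end{document}
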